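\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ss}{\mathbb{S}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{center}
{\Large Infinitely many smooth solitons \\
in every Hopf class of the Faddeev model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Dedication}

This paper is dedicated to the memory of L.~D.~Faddeev. In his talk \cite{F} in honour of C.~N.~Yang he remarked that the existence of the solitons of his model rested on numerical evidence. The theorem below is a response to that remark.

\section{Introduction}

Faddeev and Niemi proposed that the particles of pure Yang-Mills theory are closed strings, described by a $\sigma$-model with values in $\Ss^2$ \cite{F,FN,FN2}. The proposal requires this model to have static solutions of finite energy. Computations \cite{BS,HS} show many of them, in the form of rings, links and knots.

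The rigorous work has mostly concerned the least energy at a given Hopf charge $Q$. Vakulenko and Kapitanskii \cite{VK} bounded it below by a multiple of $|Q|^{3/4}$, and Wang and Zhang \cite{WZ} recently obtained the constant conjectured by Ward. Lin and Yang proved that the least energy is attained for an unspecified infinite set of charges \cite{LY1} and for $Q=\pm1$ \cite{LY2}. Their minimizers are Sobolev maps, and I know of no proof that they are everywhere smooth. The reduction to symmetric fields is studied in \cite{KL,Ry}. When space is $\Ss^3$, the Hopf map is the minimizer at large coupling \cite{GLZ}.

Here I prove that on $\RR^3$ \emph{every Hopf class contains infinitely many real analytic solutions of finite energy}. This includes $Q=\pm1$ and the vacuum class $Q=0$. The energies in each class are unbounded, and the solutions are not axially symmetric.

Each solution consists of several large concentric rings, made by bending a straight twisted vortex. The twists of the rings are large and have both signs, and their sum is $Q$. The straight vortex and its buckling were studied numerically in \cite{HJS,FH}. The picture of a soliton as a closed twisted tube is developed in \cite{FN,HSS,GSY}.

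The proof is a Lyapunov-Schmidt reduction, of the kind used for solutions of the nonlinear Schr\"odinger equation that concentrate on spheres and curves \cite{AMN,DKW}. As in \cite{WY}, the large parameter is the order of a discrete symmetry. Three things have to be supplied. The first is the nondegeneracy of the vortex, which comes from writing its second variation as a sum of squares. The second is a way past resonances with waves running along the rings. I show that only finitely many wave numbers are resonant and avoid them by an arithmetic choice of the twists. The third is control of the massless field away from the rings.

I first define the model and state the theorem. Then I treat the vortex and its linearized equation, assemble the rings, and return briefly to Yang-Mills theory.

\section{Nonlinear $\sigma$-model}

The field is a map $n:\RR^3\to\Ss^2$ tending to $e_3=(0,0,1)$ at infinity. It defines a magnetic field
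\[
B_i=\tfrac12\epsilon_{ijk}H_{jk},\qquad H_{jk}=(\partial_jn\times\partial_kn)\cdot n,
\]
whose lines of force are the preimages of points. The Hopf charge $Q$ is the linking number of two regular preimages. The energy is
\begin{equation}\label{E}
E(n)=\int_{\RR^3}\bigl(|\partial n|^2+|B|^2+\mu^2(1-n_3^2)\bigr)\,d^3x,\qquad \mu\ge0 .
\end{equation}
Faddeev's model, with any positive couplings, is the case $\mu=0$ in suitable units. The potential is included because it occurs in the Yang-Mills application. Let $\Pi_n$ be the projection orthogonal to $n$. The field equation is
\begin{equation}\label{EL}
\EE(n):=-\Pi_n\bigl[\partial_i(m_{ij}\partial_jn)+\mu^2n_3e_3\bigr]=0,
\end{equation}
where $m_{ij}=(1+|\partial n|^2)\delta_{ij}-\partial_in\cdot\partial_jn$.

\begin{theorem}
For each $\mu\ge0$ there are an odd prime $M$ and constants $\tau_*,g_*>0$ with the following property. Let $Q$ be any integer, and let $p_1,\dots,p_M$ be distinct integers with
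\[
p_i\equiv1\pmod M,\qquad \textstyle\sum_i p_i=0 .
\]
For $N\equiv-Q\pmod M$ put $q_i=(Np_i+Q)/M$. If $N$ is large enough, equation \eqref{EL} has a real analytic solution of Hopf charge $Q$, with $|n-e_3|+|\partial n|=O(|x|^{-2})$ at infinity and
\[
E(n)=2\pi g_*\sum_i|q_i|+O(1)\qquad(N\to\infty).
\]
The preimage of $-e_3$ consists of $M$ closed curves. They lie within $O(1/N)$ of concentric coplanar circles of radii $(1+o(1))|q_i|/\tau_*$, and the $i$-th curve links each neighbouring line of force $q_i$ times. The solution is not axially symmetric.
\end{theorem}

Such integers exist: take $p_i=1+(i-1)M$ for $i<M$, and let $p_M$ be minus their sum. The energy grows linearly with $N$, so each class contains infinitely many inequivalent solutions.

I describe maps near a given map $u$ by
\[
n=\frac{u+v}{|u+v|},\qquad u\cdot v=0,\qquad F_u(v)=\frac{\Pi_u\EE(n)}{|u+v|}.
\]
Then $2F_u$ is the $L^2$ gradient of $v\mapsto E(n)$, and $F_u(v)=0$ is equivalent to \eqref{EL}. The operator $L_u=F_u'(0)$ is formally self-adjoint. Where $u\equiv e_3$, the map $F_u$ is odd and $L_u=-\Delta+\mu^2$.

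The components of $B$ are $2\times2$ minors of $\partial n$, so they are affine along matrices of rank one. Hence the principal symbol of $L_u$ is at least that of $-\Delta$, and the system is strongly elliptic. Consequently G\aa rding's inequality and interior Schauder estimates hold, and $C^1$ weak solutions of \eqref{EL} are real analytic \cite[Ch.~6]{Mo}. Below, $C$ and $\delta$ denote positive constants independent of $N$.

\section{Twisted vortex}

Let $\Omega_t$ be the rotation through the angle $t$ about $e_3$. A straight vortex with twist $\tau>0$ is a field $n(x,s)=\Omega_{\tau s}U(x)$, where $x\in\RR^2$ and $s\in\RR$. It solves \eqref{EL} exactly when $U$ is critical for the energy per unit length
\[
e_\tau(U)=\int_{\RR^2}\bigl(|\partial U|^2+|\partial_1U\times\partial_2U|^2+\tau^2|\partial U_3|^2+\kappa^2(1-U_3^2)\bigr)\,d^2x,
\]
where $\kappa^2=\tau^2+\mu^2$. In polar coordinates $(\rho,\chi)$ take
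\[
U=(\sin\theta\cos\chi,\ \sin\theta\sin\chi,\ \cos\theta),\qquad \theta|_{\rho=0}=\pi,\quad\theta|_{\rho=\infty}=0,
\]
with $\theta$ depending only on $\rho$. A prime denotes $d/d\rho$, and a dot denotes $d/dy$, where $y=\log\rho$. Put $\sigma=\sin\theta$ and $G=1+\tau^2\sigma^2$. Then $e_\tau=2\pi\int(a+b+c+d)\,dy$, with
\[
a=G\dot\theta^2,\qquad b=\sigma^2,\qquad c=\kappa^2\rho^2\sigma^2,\qquad d=\rho^{-2}\sigma^2\dot\theta^2 .
\]
Two combinations will be important:
\[
\lambda=a-b,\qquad \omega=a-b-c+d .
\]

\begin{lemma}\label{profile}
The ratio $e_\tau/\tau$ attains its infimum $g_*>0$ over all pairs $(\tau,\theta)$, and the minimizing values of $\tau$ form a compact subset of $(0,\infty)$. Every minimizer satisfies
\[
\dot\theta<0,\qquad\lambda>0,\qquad\omega\ge0 .
\]
The corresponding $U$ is a smooth diffeomorphism onto $\Ss^2\setminus\{e_3\}$, and $U-e_3$ decays exponentially with all its derivatives.
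\end{lemma}

\begin{proof}
\emph{Existence.} By truncation we may assume $0\le\theta\le\pi$. Along a minimizing sequence $e_\tau\le C\tau$. Since $a+b\ge2\sigma|\dot\theta|$, we have $e_\tau\ge8\pi$, so $\tau\ge1/C$.

Call a $y$-interval $I$ a passage if $\pi/4\le\theta\le3\pi/4$ on $I$ and the values at its ends differ by $\pi/4$. Put $A(I)=\int_I\rho^2dy$. The terms $a$, $d$, $c$ and the Cauchy-Schwarz inequality give
\[
|I|\ge\tau/C,\qquad 1/(C\tau)\le A(I)\le C/\tau .
\]
There are two non-overlapping passages, $I_1$ to the left of $I_2$, and for them $A(I_2)\ge(e^{2|I_2|}-1)A(I_1)$. So $|I_2|\le C$, and hence $\tau\le C$. The term $b$ now bounds the length of every passage. Thus all passages, and with them all points where $\theta=\pi/2$, stay in a fixed bounded interval.

Pass to a limit of $\tau$ and a weak local $H^1$ limit of $\theta$. The energy is lower semicontinuous. The limit has $\sigma\in H^1(\RR)$, with $\theta\ge\pi/2$ far to the left and $\theta\le\pi/2$ far to the right. So it has the required boundary values and is a minimizer. The same argument proves the compactness assertion.

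\emph{Monotonicity.} With $S=\sigma/\rho$, a minimizer is a smooth solution of
\begin{equation}\label{ode}
\bigl[(G+S^2)\dot\theta\bigr]^{\textstyle\cdot}=\sigma\cos\theta\,\bigl[(\tau^2+\rho^{-2})\dot\theta^2+1+\kappa^2\rho^2\bigr].
\end{equation}
The constants $0,\pi/2,\pi$ also solve \eqref{ode}. So $0<\theta<\pi$, and $\pi/2$ is crossed transversally. It is crossed only once, since replacing $\theta$ by $\pi-\theta$ between two crossings would give a minimizer with a corner. By \eqref{ode}, critical points below $\pi/2$ are strict minima and those above are strict maxima. With the boundary values this excludes critical points, so $\dot\theta<0$.

\emph{The signs.} Equation \eqref{ode} gives
\begin{equation}\label{om}
\dot\omega=2(d-c)=2(\omega-\lambda).
\end{equation}
Both $\omega$ and $\dot\omega$ are integrable, so $\omega\to0$ at both ends. Put
\[
w=\omega/\rho^2,\qquad\Lambda=\lambda/\rho^2,\qquad\Psi=(1+S^2/G)\Lambda,\qquad\gamma=\dot\theta\cot\theta .
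\]
Then $\dot w=-2\Lambda$, $\dot S=(\gamma-1)S$, and
\begin{equation}\label{w}
w=(G+S^2)\theta'^2-S^2-\kappa^2\sigma^2=\Psi+S^4/G-\kappa^2\sigma^2 .
\end{equation}
Differentiating, we get
\begin{equation}\label{Psi}
\dot\Psi=-2\Lambda+2\gamma\kappa^2\sigma^2+\frac{S^4}{G}\Bigl(4-2\gamma-\frac{2\gamma}{G}\Bigr).
\end{equation}
Note that $|\gamma|<1$ wherever $\lambda\le0$. We proceed in three steps.

(i) We have $\lambda>0$ where $\theta\ge\pi/2$. There $\gamma\ge0$, so by \eqref{Psi} the inequality $\Psi\le0$ implies $\dot\Psi>0$. Suppose $\Psi(y_0)\le0$ at such a point. Then $\Psi$ is negative and increasing on $(-\infty,y_0)$. So $w$ is increasing, and hence bounded above, on this half-line. By \eqref{w}, $\theta'$ is bounded there. So is $S\le(\pi-\theta)/\rho$, and therefore $w$ is bounded below. But $S$ is bounded and $\Psi$ is increasing, so $\dot w=-2\Lambda$ exceeds a positive constant near $-\infty$. This is a contradiction.

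(ii) We have $\omega\ge0$. At a negative minimum of $\omega$, \eqref{om} gives $c=d$ and $\lambda=\omega<0$. By (i), $\gamma<0$ there. The condition $\ddot\omega\ge0$ gives both $\dot\lambda\le0$ and $(d/c)^{\textstyle\cdot}\ge0$, and the latter means $\ddot\theta/\dot\theta\ge2$. Also $\lambda<0$ implies $\tau^2\dot\theta^2<1$. Hence
\[
\dot\lambda=2G\dot\theta\ddot\theta-2\gamma\sigma^2(1-\tau^2\dot\theta^2)>0,
\]
a contradiction.

(iii) If $\lambda$ had a first zero, then $\gamma<0$ and $\dot\Psi\le0$ there. But \eqref{w} and \eqref{Psi} give $\dot\Psi=-2\gamma w+(S^4/G)(4-2\gamma/G)>0$. So $\lambda>0$ everywhere.

\emph{The origin.} Where $\theta>\pi/2$, the inequality $\lambda>0$ gives $\gamma\ge1-C\sigma^2$. Thus $(\log S)^{\textstyle\cdot}\ge-C\sigma^2$, and $S$ has a finite limit $S_0$ as $\rho\to0$. Since $w$ is monotone, \eqref{w} shows that $\theta'$ has a limit, possibly infinite. By l'H\^opital's rule this limit is $-S_0$. Hence $\Omega_{\tau s}U$ is of class $C^1$. It solves \eqref{EL} off a line, so it is a weak solution everywhere, and it is analytic. Moreover $S_0^4=w(-\infty)>0$, because $w\ge0$ is strictly decreasing. So $U$ is a diffeomorphism.

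\emph{Infinity.} From $w\ge0$ we get $\theta'\le-\delta\theta$ for large $\rho$, so $\theta$ decays exponentially. Then $\omega\to0$ gives $\dot\theta\to0$. Integrating \eqref{ode} from infinity gives exponential decay of $\dot\theta$, and differentiating it gives the decay of the higher derivatives.
\end{proof}

From now on $(\tau_*,U)$ is a minimizer with the largest possible $\tau$.

\section{Linearized equation}

For the straight vortex $n=\Omega_{\tau s}U$ define operators $L(j)$ on the plane by
\[
L_n\bigl(e^{ij\tau s}\Omega_{\tau s}v(x)\bigr)=e^{ij\tau s}\Omega_{\tau s}L(j)v .
\]
Extend them to all $\CC^3$-valued functions by letting $1-\Delta$ act on the normal component $U\cdot v$. This does not change the kernel. In a basis of eigenvectors of $\Omega_t$ we have $L(j)=D(j)+V(j)$, where
\[
D(j)=-\Delta+\operatorname{diag}\bigl(\mu^2+\tau^2(j+1)^2,\ \mu^2+\tau^2(j-1)^2,\ 1\bigr).
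\]
The operator $V(j)$ has order two, is polynomial in $j$, and has exponentially decaying coefficients. So for real $j$ the operator $L(j):H^2\to L^2$ is self-adjoint and Fredholm, except at the thresholds $j=\pm1$ when $\mu=0$.

\begin{lemma}\label{kernel}
The kernel of $L(0)$ is spanned by $\partial_1U$, $\partial_2U$ and $e_3\times U$.
\end{lemma}

\begin{proof}
Since $\dot\theta<0$, every tangent field has the form $v=-\eta\,\dot U+\beta\,e_3\times U$ away from the origin. First let $\eta(y,\chi)$ and $\beta(y,\chi)$ have compact support. Consider the map which, at the point with coordinates $(Y,\chi)$, $Y=y+\varepsilon\eta$, has polar angle $\theta(y)$ and azimuth $\alpha=\chi+\varepsilon\beta$. Its derivative at $\varepsilon=0$ is $v$, and its energy is
\[
\iint\Bigl(\frac{a(1+Y_\chi^2)+b\bigl[\dot\alpha^2+(\alpha_\chi\dot Y-\dot\alpha Y_\chi)^2\bigr]+d\,e^{-2\varepsilon\eta}\alpha_\chi^2}{\dot Y}+c\,e^{2\varepsilon\eta}\dot Y\Bigr)dy\,d\chi .
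\]
Since $U$ is critical, the coefficient of $\varepsilon^2$ is $\langle L(0)v,v\rangle$. Its density is
\[
b\bigl[(\dot\eta+\beta_\chi)^2+(\dot\beta-\eta_\chi)^2\bigr]+d(\dot\eta+2\eta-\beta_\chi)^2+\lambda(\dot\eta^2+\eta_\chi^2)+2(c-d)(\eta^2+\eta\dot\eta).
\]
By \eqref{om} the last term equals $2\lambda\eta\dot\eta-(\omega\eta^2)^{\textstyle\cdot}$. Therefore
\begin{multline}\label{squares}
\langle L(0)v,v\rangle=\iint\Bigl(b\bigl[(\dot\eta+\beta_\chi)^2+(\dot\beta-\eta_\chi)^2\bigr]+d(\dot\eta+2\eta-\beta_\chi)^2\\
+\lambda\bigl[(\dot\eta+\eta)^2+\eta_\chi^2-\eta^2\bigr]\Bigr)dy\,d\chi .
\end{multline}
The mean values of $\eta,\beta$ over $\chi$ decouple from the rest. On the rest, $\int(\eta_\chi^2-\eta^2)\,d\chi\ge0$, so all terms are nonnegative. For the mean values, subtracting $(\omega\eta^2)^{\textstyle\cdot}$ once more turns the density in \eqref{squares} into
\begin{equation}\label{radial}
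b\dot\beta^2+\tfrac12(a+b+\omega)\dot\eta^2+\tfrac12(c+d)(\dot\eta+2\eta)^2 .
\end{equation}

Now let $v$ be a real element of the kernel. It is smooth, and radial cutoffs (logarithmic at the origin) approximate it in $H^1(\RR^2)$ by fields with compact support in $\RR^2\setminus\{0\}$. The quadratic form tends to zero along this sequence, so each of the nonnegative terms above vanishes for $v$. By \eqref{radial}, the mean of $\eta$ is zero and the mean of $\beta$ is constant. By \eqref{squares}, $\eta=\rho^{-1}(c_1\cos\chi+c_2\sin\chi)$ and $\beta_\chi=-\dot\eta$. So the kernel has dimension at most three, and the three listed fields belong to it by symmetry.
\end{proof}

Let $P=\operatorname{diag}(1,-1,1)$. Of these three fields only $\partial_1U$ satisfies
\begin{equation}\label{refl}
v(x_1,-x_2)=Pv(x_1,x_2);
\end{equation}
the other two satisfy it with the opposite sign. Thus $L(0):H^{10}\to H^8$ is invertible on rotation-equivariant fields obeying \eqref{refl}. It remains so with a small exponential weight. The analytic implicit function theorem gives vortices $U_\tau$ of the same radial form for $\tau$ near $\tau_*$. They depend analytically on $\tau$ and decay exponentially, uniformly in $\tau$. I write $L_\tau(j)$ for their operators.

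The function
\[
g(\tau)=e_\tau(U_\tau)/\tau
\]
is analytic and at least $g_*$. By the choice of $\tau_*$ it exceeds $g_*$ for $\tau>\tau_*$. So it is not constant, and $\tau_*$ is a \emph{strict} local minimum of $g$.

G\aa rding's inequality on $\RR^3$ gives, uniformly for $\tau$ near $\tau_*$ and for tangent $v$,
\begin{equation}\label{large}
\langle L_\tau(j)v,v\rangle\ge(\delta j^2-C)\|v\|^2 .
\end{equation}
For small $j$ positivity cannot be expected, because the vortex is seen to buckle \cite{FH}. The next lemma takes its place. The treatment of the logarithm at the threshold is an elementary case of an idea developed in \cite{MS}.

\begin{lemma}\label{finite}
For $\tau=\tau_*$, the operator $L(j)$ has a kernel for only finitely many real $j\ne\pm1$.
\end{lemma}

\begin{proof}
By \eqref{large} we may take $j$ bounded. The operator preserves each sector $v(\Omega_tx)=e^{ilt}\Omega_tv(x)$, $l\in\mathbb Z$. G\aa rding's inequality on a large disc and the smallness of $V$ outside it give
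\[
\langle L(j)v,v\rangle\ge\delta\|\partial v\|^2-C\int e^{-\delta|x|}|v|^2 .
\]
For $l\neq0$ we have $\|\partial v\|^2\ge(|l|-1)^2\int|v|^2/|x|^2$ in the sector $l$. So only finitely many sectors can contain a kernel. Fix one of them.

By the analytic Fredholm theorem, on an interval free of thresholds $L(j)$ is either nowhere invertible or invertible off a discrete set. For $\mu>0$ this and \eqref{large} finish the proof. For $\mu=0$ they give discreteness in $|j|>1$. It remains to prove invertibility for all $j\neq1$ close to $1$, on both sides. Indeed, this gives discreteness in $(-1,1)$ as well, and complex conjugation, which sends $(j,l)$ to $(-j,-l)$, deals with $j=-1$.

Choose $\delta$ so that the coefficients of $V$ are $O(e^{-3\delta|x|})$, and let $\HH$ be our sector of $e^{-\delta|x|}L^2$. The substitution $f=D(j)v$ shows that $L(j)$ has a kernel exactly when
\[
T(j)=1+V(j)D(j)^{-1}
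\]
has a kernel in $\HH$. Only one entry of $D(j)^{-1}$ is singular at $j=1$. Its integral kernel is $K_0(|z||x-x'|)/2\pi$, where $z=\tau(j-1)$. The series for the Bessel function $K_0$ shows that
\[
K_0(|z|t)+\log|j-1|\,I_0(zt)
\]
is entire in $z$ and bounded by $C(1+|\log t|)e^{2|z|t}$. By the addition formula
\[
I_0(z|x-x'|)=\sum_\nu(-1)^\nu I_\nu(z\rho)I_\nu(z\rho')e^{i\nu(\chi-\chi')},
\]
the coefficient of the logarithm has rank at most one in each sector. Hence
\[
T(j)f=T_0(j)f+\log|j-1|\;\psi_j(f)\,\phi_j,\qquad T_0(j)=1+V(j)\mathcal G(j).
\]
Here the vector $\phi_j\in\HH$, the functional $\psi_j$, and the regular part $\mathcal G(j):\HH\to e^{\delta|x|}H^2$ of the resolvent are holomorphic near $j=1$.

The operator $T_0(j)$ is Fredholm of index zero. To see this, take a large $m$. Then $1+V(m-\Delta)^{-1}=(m-\Delta+V)(m-\Delta)^{-1}$ is invertible on $\HH$ by G\aa rding's inequality. Its difference from $T_0$ is compact, because $\mathcal G-(m-\Delta)^{-1}$ maps into $H^4_{\rm loc}$ and $V$ decays.

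Consider now the holomorphic family on $\HH\oplus\CC$
\[
(f,\zeta)\mapsto\bigl(T_0(j)f+\zeta\phi_j,\ \psi_j(f)-\varepsilon\zeta\bigr).
\]
It is Fredholm of index zero. So near $(j,\varepsilon)=(1,0)$ it has a kernel exactly on the zero set of a holomorphic function $\mathcal D(j,\varepsilon)$, the determinant of a finite-dimensional reduction. For $\varepsilon=1/\log|j-1|$ it has a kernel exactly when $T(j)$ does. Discreteness for $j>1$ shows that $\mathcal D\not\equiv0$. After division by a power of $j-1$ we therefore have, for some integer $r\ge0$,
\[
|\mathcal D(j,\varepsilon)|\ge|\varepsilon|^r/C-C|j-1| .
\]
At $\varepsilon=1/\log|j-1|$ the right side is positive for all small $|j-1|\ne0$.
\end{proof}

\section{Concentric rings}

Let $\mathcal S$ be the finite set consisting of $\pm1$ and the nonzero values of $j$ in Lemma~\ref{finite}. Choose an odd prime $M$ that divides the numerator of no rational element of $\mathcal S$, written in lowest terms. Let $p_i$ be as in the theorem. Since $M$ does not divide $p_i$,
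\[
Ml/p_i\notin\mathcal S\qquad\text{for all integers } l .
\]
The numbers $|p_i|$ are distinct, because $M>2$. Fix a closed interval $\Theta$ centred at $\tau_*$, so short that for $\tau\in\Theta$:
\begin{itemize}
\item $L_\tau(Ml/p_i)$ is invertible for all $i$ and all $l\ne0$;
\item Lemma~\ref{kernel} holds for $U_\tau$;
\item $g(\tau)>g_*$ unless $\tau=\tau_*$;
\item the intervals $|p_i|/\Theta$ are disjoint.
\end{itemize}
The first condition can be met because, by \eqref{large}, it concerns only finitely many $l$. The second can be met because the dimension of a kernel is upper semicontinuous.

For $N\equiv-Q\pmod M$ put $k=(N+Q)/M$. The integers $q_i=(Np_i+Q)/M$ satisfy
\[
q_i\equiv k\pmod N,\qquad\textstyle\sum_i q_i=Q .
\]
Take radii $R=(R_1,\dots,R_M)$ with $\tau_i=|q_i|/R_i\in\Theta$. For large $N$ the radii and their differences are of order $N$. Let $\hat U_\tau$ be $U_\tau$ with its profile $\theta$ cut off smoothly between $\rho=\sqrt N$ and $\rho=2\sqrt N$. In cylindrical coordinates $(r,\varphi,z)$ define
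\[
u=\Omega_{q_i\varphi}\,\hat U_{\tau_i}(r-R_i,z)
\]
in the tube of radius $2\sqrt N$ about the circle $r=R_i$, $z=0$, and $u=e_3$ outside these $M$ tubes. Two lines of force in the $i$-th tube have linking number $q_i$; this fixes the sign convention. Different tubes are unlinked, so $u$ has Hopf charge $Q$.

Call a field $f$ symmetric if
\[
f(r,\varphi+2\pi/N,z)=\Omega_{2\pi k/N}f(r,\varphi,z),\qquad f(r,-\varphi,-z)=Pf(r,\varphi,z).
\]
The map $u$ and the tangent fields $Z_i=\partial u/\partial R_i$ are symmetric, and $F_u$ preserves symmetry. Put $h(x)=1+|x|/N$. Let $\XX$ and $\YY$ be the spaces of symmetric fields tangent along $u$, with the norms
\[
\|v\|_\XX=\sup_xh(x)^2\|v\|_{C^{2,1/2}(B_1(x))},\qquad
\|f\|_\YY=\sup_xh(x)^6\|f\|_{C^{0,1/2}(B_1(x))},
\]
where $B_1(x)$ is the unit ball about $x$. All estimates below are uniform in $R$.

In the $i$-th tube use the coordinates $x_1=r-R_i$, $x_2=z$ and $s=q_i\varphi/\tau_i$. The metric is $dx_1^2+dx_2^2+(1+x_1/R_i)^2ds^2$, and $u=\Omega_{\tau_is}\hat U_{\tau_i}$. The straight vortex is an exact, exponentially decaying solution, so
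\begin{equation}\label{err}
\|\EE(u)\|_\YY\le C/N,\qquad E(u)=2\pi\sum_i|q_i|\,g(\tau_i)+O(1).
\end{equation}
Write $F_u(v)=\EE(u)+L_uv+\NN(v)$. In the tubes $h$ is bounded, and outside them $\NN$ is cubic. Hence, on the unit ball of $\XX$,
\begin{equation}\label{nonlin}
\|\NN(v)-\NN(\tilde v)\|_\YY\le C\bigl(\|v\|_\XX+\|\tilde v\|_\XX\bigr)\|v-\tilde v\|_\XX .
\end{equation}

For $\mu=0$, inverting the Laplacian on a region of size $N$ would normally cost a factor $N^2$. The symmetry prevents this loss.

\begin{lemma}\label{free}
Let $K(x)=e^{-\mu|x|}/(4\pi|x|)$ and let $N$ be large. Suppose that $f:\RR^3\to\CC$ satisfies $f(\Omega_{2\pi/N}x)=e^{2\pi ik/N}f(x)$ and $|f|\le h^{-6}$. Then $|K*f|\le Ch^{-2}$.
\end{lemma}

\begin{proof}
The convolution has the same symmetry as $f$, so
\[
(1-e^{2\pi ik/N})^3(K*f)(x)=\int\tilde K(x,x')f(x')\,d^3x',
\]
where
\[
\tilde K(x,x')=\sum_{m=0}^3(-1)^m\binom3mK(\Omega_{2\pi m/N}x-x').
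\]
The factor on the left stays away from zero, since $k/N\to1/M$. Write $h=h(x)$ and $t=|x-x'|$. The rotations move $x$ by less than $20h$. For $t\ge40h$ we bound the third difference by the third derivative in the angle. The rotation may be applied to either point, and $|\partial^mK(x)|\le C|x|^{-m-1}$, so
\[
|\tilde K|\le CN^{-3}\sum_{m=1}^3\frac{\min(|x|,|x'|)^m}{t^{m+1}} .
\]
For $t\le Nh/2$ we have $|f(x')|\le Ch^{-6}$. So the region $t\le40h$ contributes at most $Ch^{-4}$. The region $40h\le t\le Nh/2$, where $|\tilde K|\le Ch^3t^{-4}$, contributes at most the same. For $t\ge Nh/2$ we have $|x'|\le3t$, and the contribution is at most
\[
CN^{-3}(Nh)^{-2}\int|x'|\,h(x')^{-6}d^3x'\le CN^{-1}h^{-2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lin}
For large $N$ and every $f\in\YY$ there is a unique pair $(v,\xi)\in\XX\times\RR^M$ with
\[
L_uv=f+\sum_i\xi_iZ_i,\qquad\int Z_i\cdot v=0\quad(i=1,\dots,M).
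\]
It satisfies $\|v\|_\XX+|\xi|\le C\|f\|_\YY$.
\end{lemma}

\begin{proof}
Suppose the estimate fails. Then there are solutions with $N\to\infty$, $\|v\|_\XX+|\xi|=1$ and $\|f\|_\YY\to0$. Fix a tube and pass to a subsequence along which $\tau_i\to\tau$, $\xi$ converges, and $v$ converges locally in $C^2$ in the coordinates $(x_1,x_2,s)$. The limit of $\Omega_{-\tau_is}v$ is bounded in $C^2$ and periodic in $s$, with period
\[
\lim 2\pi R_i/N=2\pi|p_i|/(M\tau).
\]
Its Fourier coefficients $v^{(l)}$ therefore satisfy
\[
L_\tau(Ml/p_i)\,v^{(l)}=0\quad(l\ne0),\qquad L_\tau(0)\,v^{(0)}=-\xi_i\,\partial_1U_\tau .
\]
For $j=Ml/p_i$ the function $D(j)v^{(l)}$ decays exponentially. All three masses in $D(j)$ are positive, since $j\ne\pm1$, so $v^{(l)}$ decays exponentially too. By the choice of $M$ and $\Theta$ we get $v^{(l)}=0$ for $l\ne0$.

Pairing the equation for $v^{(0)}$ with $\partial_1U_\tau$ shows that the limit of $\xi_i$ is zero. Thus $v^{(0)}$ lies in the kernel of $L_\tau(0)$. It satisfies \eqref{refl}, so it is a multiple of $\partial_1U_\tau$. The condition $\int Z_i\cdot v=0$ holds over each period and passes to the limit by dominated convergence. Hence $v^{(0)}=0$. By symmetry, $v\to0$ in $C^2$ within any fixed distance of the circles, and $\xi\to0$.

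Next, $(-\Delta+\mu^2)(v_1+iv_2)$ differs from $f_1+if_2$ by a function supported in the tubes. At distance $t$ from the circles this function is at most
\[
Ce^{-\delta t}\bigl(|v|+|\partial v|+|\partial^2v|+|\xi|\bigr),
\]
so it tends to zero uniformly. Lemma~\ref{free} gives $\sup h^2|v_1+iv_2|\to0$. Where $u_3\ge1/2$, the relation $u\cdot v=0$ controls $v_3$. The remaining points lie within a fixed distance of the circles. So $\sup h^2|v|\to0$, and Schauder estimates give $\|v\|_\XX\to0$. This contradiction proves the estimate.

For existence, fix $N$ and complete the compactly supported symmetric tangent fields in the norm $(\|\partial v\|_2^2+\mu^2\|v\|_2^2)^{1/2}$. Outside a compact set $L_u=-\Delta+\mu^2$. So by G\aa rding's inequality its quadratic form is coercive up to a compact term, and the problem for $(v,\xi)$ is Fredholm of index zero. The space $\YY\subset L^{6/5}$ lies in the dual space. A weak solution with $f\in\YY$ is locally in $C^{2,1/2}$, and it belongs to $\XX$ by Lemma~\ref{free} and Schauder estimates. The estimate just proved gives uniqueness, and hence existence.
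\end{proof}

\begin{proof}[Proof of the theorem]
By \eqref{err}, \eqref{nonlin}, Lemma~\ref{lin} and the contraction principle, for each $R$ there is a unique small $v\in\XX$ with
\begin{equation}\label{red}
F_u(v)=\sum_i\xi_iZ_i,\qquad\int Z_i\cdot v=0,
\end{equation}
and it satisfies $\|v\|_\XX\le C/N$. For fixed $N$ it is continuously differentiable in $R$. This follows from the implicit function theorem in the space $\{v\in\XX:L_uv\in\YY\}$. Here tangent fields for nearby $R$ are identified by orthogonal projection, which is the identity outside a compact set.

Put $n_R=(u+v)/|u+v|$ and $\Phi(R)=E(n_R)$. We have
\[
\Phi(R)-E(u)=2\int_0^1\!\!\int F_u(tv)\cdot v\,d^3x\,dt
\]
and
\[
F_u(tv)=(1-t)\EE(u)+tF_u(v)+\NN(tv)-t\NN(v).
\]
The first term contributes $O(1)$, because the tubes have volume $O(N^2)$. The second contributes nothing, by \eqref{red}. The last two contribute at most $C\|v\|_\XX^3\int h^{-8}=O(1)$. Thus
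\[
\Phi(R)=2\pi\sum_i|q_i|\,g(\tau_i)+O(1).
\]
Each $|q_i|$ is of order $N$, and $\tau_*$ is the only minimum point of $g$ on $\Theta$. So for large $N$ the minimum of $\Phi$ is attained at an interior point. At this point
\[
\tau_i=\tau_*+o(1),\qquad\Phi=2\pi g_*\sum_i|q_i|+O(1).
\]

I claim that $\xi=0$ there. In the chart $n\mapsto n/(n\cdot u)-u$, with $u$ held fixed, the vector $\partial n_R/\partial R_m$ is represented by
\[
W_m=Z_m+\partial_{R_m}v+(Z_m\cdot v)(u+v).
\]
Hence $0=\partial_{R_m}\Phi=2\sum_i\xi_i\int Z_i\cdot W_m$. Differentiating the constraint in \eqref{red} gives
\[
\int Z_i\cdot\partial_{R_m}v=-\int\partial_{R_m}Z_i\cdot v=O(1),
\]
since $Z_i$ and its derivatives decay exponentially away from a circle of length $O(N)$. Therefore $\int Z_i\cdot W_m=\delta_{im}\|Z_i\|_2^2+O(1)$, while $\|Z_i\|_2^2\ge N/C$. This matrix is invertible, so $\xi=0$.

Thus $n=n_R$ solves \eqref{EL} and is real analytic. It has the stated decay because $v\in\XX$. The maps $(u+tv)/|u+tv|$ join it to $u$, so its Hopf charge is $Q$.

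The map $n$ is within $O(1/N)$ of $u$ in $C^2$, and $U$ is a diffeomorphism. So $-e_3$ is a regular value of $n$, and its preimage consists of $M$ curves within $O(1/N)$ of the circles, with the same linking numbers $q_i$. Finally, suppose that rotations about some axis acted on $n$ as rotations of the target. Then these curves would be orbits, and all the $|q_i|$ would equal the same winding number. But they are distinct for large $N$.
\end{proof}

\section{$SU(2)$ Yang-Mills theory}

The static Yang-Mills energy in \cite{F,FN2} contains the field $n$, a second unit vector, a supercurrent and a density $\varrho$. Freeze $\varrho$ at a condensate value and take the second vector constant. Discard the supercurrent and the commutator of the off-diagonal gluons in the Maxwell term. The energy density of \cite{F} then reduces to
\[
\varrho^2|\partial n|^2+\tfrac14H_{ik}^2-\tfrac34\varrho^4n_3^2 ,
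\]
which is \eqref{E} with $\mu>0$, up to a constant and a choice of units. So this truncation, with or without its potential, has an infinite tower of smooth closed-string solutions at each value of the charge. In particular, such solutions need not carry any net Hopf charge.

The theorem concerns the classical $\sigma$-model only. It does not justify the truncation or the condensate. The solutions are excited states, and I do not claim that they are stable. Their lines of force are linked, but each core curve is unknotted. The existence of a minimizer at every charge, and of smooth solutions with knotted cores, is not settled here.

\end{document}
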